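\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewenvironment{proof}[1][Proof]
  {\par\noindent{\bf #1:}\ }{\ $\blacksquare$\par\medskip}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Bis}{\operatorname{Bis}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\KK}{\mathcal K(n,D,\Lambda)}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
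\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\begin{center}
{\Large\bf Betti numbers and Ricci flow of collapsed K\"ahler manifolds
with bisectional curvature bounded below}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small
\hspace{0.15\linewidth}
\begin{minipage}[t]{0.75\linewidth}
Let $X$ be a compact K\"ahler manifold with bisectional curvature at least
$-1$ and diameter at most $D$. We show that, if $X$ is not uniruled, its Betti
numbers over any field are bounded in terms of $D$ and the dimension. No
assumption on the volume is made. The bound follows from a smoothing theorem:
the Ricci flow exists for a definite time, with curvature at most $C/t$,
whenever the mean scalar curvature of $X$ is bounded above. This last
condition is also necessary.
\end{minipage}
}

\tableofcontents

\section{Introduction}

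All manifolds in this paper are compact and connected, and $n$ is the complex
dimension. A general reference for the Ricci flow is \cite{CLN}.

\subsection{An overview}

Gromov \cite{Gromov} proved that the Betti numbers of a Riemannian manifold
are bounded in terms of its dimension, its diameter and a lower bound for its
sectional curvature. The volume does not enter, so the theorem applies to
manifolds which are arbitrarily {\bf collapsed}. Sectional curvature cannot be
replaced by Ricci curvature (\cite{ShaYang}).

On a K\"ahler manifold there is an intermediate notion, the {\bf bisectional
curvature} $\Bis$ (Definition \ref{bis}). It is natural to ask whether
Gromov's theorem holds under a lower bound for $\Bis$. Gromov's proof does not
apply, because it rests on Toponogov's theorem. The Bochner method
(\cite{Li}, \cite{Gallot}) bounds $h^{p,0}$ and $h^{1,1}$, but it does not
reach the other Hodge numbers.

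The answer is known when the volume is bounded below. Bamler, Cabezas-Rivas and
Wilking \cite{BCW} showed that in this case the Ricci flow exists for a
definite time and makes the curvature bounded; an earlier result of this kind,
for three-manifolds, is due to Simon \cite{Simon}. A local version was obtained
by Lee and Tam \cite{LeeTam}. Non-collapsed limits were studied by Liu
\cite{LiuGH} and Lott \cite{Lott}.

We replace the volume bound by a cohomological condition. The {\bf mean scalar
curvature} of a K\"ahler manifold $(X,\omega)$ is
\begin{equation}\label{mean}
 \overline R=\frac1{\Vol X}\int_X R\,dV
 =4\pi n\,\frac{c_1(X)\cdot[\omega]^{n-1}}{[\omega]^n}.
\end{equation}
Denote by $\KK$ the class of $n$-dimensional K\"ahler manifolds with
\[ \Bis\geq-1,\qquad \diam\leq D,\qquad \overline R\leq\Lambda. \]
This class contains arbitrarily collapsed manifolds, such as products with
small flat tori. Our main result is as follows.

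\begin{theorem}\label{intro-flow}
There are positive constants $T$ and $C$, depending only on $n,D,\Lambda$, with
the following property. For every manifold in $\KK$, the Ricci flow exists on
$[0,T]$ and satisfies
\[ |\Rm|\leq C/t,\qquad \Bis\geq-C. \]
\end{theorem}

\begin{proof} See Theorem \ref{main}. \end{proof}

The condition on $\overline R$ cannot be weakened: a flow which exists up to
time $T$ has $\overline R\leq n/T$ (Remark \ref{necessary}). In particular, by
\cite{BCW}, our condition follows from a lower bound for the volume.

For a manifold which is not uniruled, $\overline R\leq0$ in every K\"ahler
class. For such manifolds we obtain a complete answer to the question above.

\begin{theorem}\label{intro-betti}
Let $X$ be an $n$-dimensional K\"ahler manifold which is not uniruled, with
$\Bis\geq-1$ and $\diam X\leq D$. Then for every field $F$
\[ \sum_i\dim H^i(X,F)\leq C(n,D). \]
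Those $X$ which have finite fundamental group belong to finitely many
diffeomorphism types.
\end{theorem}

\begin{proof} See Corollary \ref{nonuniruled}. \end{proof}

For uniruled manifolds we prove the same statements with constants which depend
also on $\Lambda$. We do not know how to remove this dependence from the bound
for the Betti numbers. In the polarized case, what is left open concerns only
manifolds covered by rational curves of arbitrarily small area (Corollary
\ref{curves}).

The proof is based on the {\bf Ricci potential} $u$, defined by
$\rho=\alpha+\ddb u$, where $\rho$ is the Ricci form and $\alpha$ is harmonic.
The function $u$ is not uniformly bounded. However, it is almost
plurisubharmonic, and for this reason it changes by a bounded amount from one
dyadic scale to the next. This property is insensitive to collapsing. It allows
us to improve a curvature bound $A/t$ to a bound of order $\sqrt A\log A/t$.

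Several ideas come from earlier work. The growth estimate is a variant of Liu's
three circle theorem \cite{Liu3}. Potential theory and averages of the scalar
curvature were used by Shi \cite{Shi97} and by Ni and Tam \cite{NiTam} to
control the flow on open manifolds with $\Bis\geq0$. The differential
inequality for the negative part of the curvature, and the plan of estimating
this part through a linear equation, are taken from \cite{BCW}.

\subsection{Contents}

\begin{itemize}
\item Section \ref{prelim} fixes the conventions and collects known facts on
bisectional curvature and on the heat equation along the Ricci flow.

\item In Section \ref{static} we work with a fixed metric. We bound the
harmonic part of the Ricci form and estimate the growth of the Ricci potential.

\item In Section \ref{upper} we let the Ricci potential evolve by the heat
equation. We show that the growth estimate persists, and deduce an upper bound
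for the curvature.

\item Section \ref{lower} deals with the lower bound for the curvature. The
gradient of the Ricci potential controls the loss of volume at each scale, and
this takes the place of an injectivity radius bound.

\item In Section \ref{last} the two estimates are combined by a continuity
argument, and the topological consequences are derived.
\end{itemize}

\section{K\"ahler manifolds and the Ricci flow}\label{prelim}

The results of this section are known. Throughout the paper, $C_n$ stands for a
positive constant which depends only on $n$ and may change from line to line.

\subsection{Bisectional curvature}

Let $(X,g,J,\omega)$ be a K\"ahler manifold. We use the Riemannian
normalization for the Ricci tensor, the scalar curvature $R$ and the Laplacian
$\Delta=\tr\nabla^2$.

\begin{definition}\label{bis}
The {\bf bisectional curvature} of unit vectors $v,w\in T_xX$ is
$\Bis(v,w)=\Rm(v,Jv,Jw,w)$. The sign is chosen so that $\Bis(v,v)$ is the
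sectional curvature of the plane $\langle v,Jv\rangle$.
\end{definition}

For an orthonormal frame $e_1,Je_1,\dots,e_n,Je_n$, put $B_{ij}=\Bis(e_i,e_j)$.
Then $\Ric(e_i,e_i)=\sum_jB_{ij}$ and $R=2\sum_{i,j}B_{ij}$.

Let $\mathbb I$ be the K\"ahler curvature tensor of constant holomorphic
sectional curvature $2$. Its bisectional curvature takes values in $[1,2]$.

\begin{definition}
We denote by $\ell(x)$ the least number $\ell\geq0$ such that
$\Rm_x+\ell\,\mathbb I$ has non-negative bisectional curvature.
\end{definition}

\begin{claim}\label{algebra}
If $\Bis\geq-1$, then $\ell\leq1$. In general,
\[ \Bis\geq-2\ell,\quad \Ric\geq-2n\ell g,\quad R\geq-4n^2\ell,\quad
   |\Rm|\leq C_n(|R|+\ell). \]
\end{claim}

\begin{proof}
Only the last inequality needs comment. For the tensor $\Rm+\ell\,\mathbb I$,
each bisectional curvature lies between $0$ and half the scalar curvature. A
K\"ahler curvature tensor is determined by its bisectional curvatures, and the
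inequality follows.
\end{proof}

A real $(1,1)$-form can be written at a point as
$\eta=\sum\eta_i\,e^i\wedge Je^i$, in a frame where
$\omega=\sum e^i\wedge Je^i$. We set $|\eta|^2=\sum\eta_i^2$ and
$\tr\eta=2\sum\eta_i$. Then $\tr\rho=R$ and $\tr(\ddb u)=\Delta u$. More
precisely,
\begin{equation}\label{levi}
 2\,(\ddb u)(v,Jv)=\nabla^2u(v,v)+\nabla^2u(Jv,Jv).
\end{equation}
Let $\Delta_H=-(dd^*+d^*d)$. For closed $\eta$ we have
$\Delta_H\eta=\ddb\tr\eta$. The Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
 \langle\Delta_H\eta,\eta\rangle=\tfrac12\Delta|\eta|^2-|\nabla\eta|^2
 -\sum_{i,j}B_{ij}(\eta_i-\eta_j)^2 .
\end{equation}

We use the following mean value inequality. Its constant does not depend on the
volume.

\begin{theorem}\label{moser}
Assume that $\Ric\geq-ng$ and $\diam X\leq D$. Let $v\geq0$ be a Lipschitz
function with $\Delta v\geq-cv$ in the weak sense. Then
\[ \max v^2\leq \frac{C(n,D,c)}{\Vol X}\int_Xv^2\,dV. \]
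\end{theorem}

\begin{proof}
See \cite{Li}, \cite{Gallot}, or \cite[Chapter 9]{Petersen}.
\end{proof}

\subsection{Evolution equations}

Let $g(t)$ be the solution of $\partial_tg=-2\Ric$ with $g(0)=g$. It is
K\"ahler, and it can be continued as long as the curvature stays bounded. We
have
\[ \partial_t\omega=-2\rho,\qquad \partial_t\,dV=-R\,dV,\qquad
   \partial_t\rho=\ddb R. \]
The distance and the closed balls of $g(t)$ are denoted by $d_t$ and
$B_t(x,r)$.

\begin{proposition}\label{bcw}
Along the K\"ahler--Ricci flow,
\[ \heat\ell\leq R\,\ell+C_n\ell^2 \]
in the barrier sense.
\end{proposition}

\begin{proof}
This is the K\"ahler case of \cite[Proposition 2.2]{BCW}. It is a pointwise
computation, which uses no assumption on the volume.
\end{proof}

It is essential that the coefficient of $R\,\ell$ equals $1$. The same
coefficient occurs for $(1,1)$-forms.

\begin{lemma}\label{forms}
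Let $\eta(t)$ be real $(1,1)$-forms with $\partial_t\eta=\Delta_H\eta$. Then the
function $z=\sqrt{1+|\eta|^2}$ satisfies
\[ \heat z\leq(R+4n^2\ell)\,z. \]
\end{lemma}

\begin{proof}
The change of the metric contributes $4\sum_{i,j}B_{ij}\eta_i^2$ to
$\partial_t|\eta|^2$. By \eqref{weitz},
\[ \heat|\eta|^2=-2|\nabla\eta|^2+4\sum_{i,j}B_{ij}\eta_i\eta_j. \]
The numbers $B_{ij}+2\ell$ are non-negative, and their sum is
$\frac12(R+4n^2\ell)$. Hence
\[ \sum B_{ij}\eta_i\eta_j\leq\sum(B_{ij}+2\ell)\eta_i\eta_j
   \leq\tfrac12(R+4n^2\ell)\,z^2. \]
It remains to use $\heat z^2=2z\heat z-2|\nabla z|^2$ and
$|\nabla z|\leq|\nabla\eta|$.
\end{proof}

\subsection{The heat equation along the flow}

\begin{lemma}\label{bernstein}
Let $v$ be a solution of $\partial_tv=\Delta_{g(t)}v$ for $t\geq s$.
\begin{description}
\item[(i)] If $v(s)$ is $G$-Lipschitz, then $|\nabla v(t)|\leq G$ for $t>s$.
\item[(ii)] If $|v(s)|\leq M$, then $|\nabla v(t)|\leq M/\sqrt{2(t-s)}$.
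\item[(iii)] Let $t\geq2s$ and $A\geq1$. Assume that $|\Rm|\leq2A/t$ and
$|\nabla v|\leq G$ on the time interval $[t/2,t]$. Then
$|\nabla^2v(t)|\leq C_nG\sqrt{A/t}$.
\end{description}
\end{lemma}

\begin{proof}
By approximation, we may assume that $v(s)$ is smooth. Along the Ricci flow,
\[ \heat v^2=-2|\nabla v|^2,\qquad \heat|\nabla v|^2=-2|\nabla^2v|^2. \]
The maximum principle for $|\nabla v|^2$ gives (i), and the maximum principle
for $2(t-s)|\nabla v|^2+v^2$ gives (ii).

The Hessian of $v$ solves the Lichnerowicz heat equation, so
$\heat|\nabla^2v|^2\leq c\,|\Rm|\,|\nabla^2v|^2$ with $c=c(n)\geq1$. Let
$\tau=t/(2cA)$, and let $\sigma\in[0,\tau]$ be the time elapsed since $t-\tau$.
Then $\sigma|\nabla^2v|^2+|\nabla v|^2$ is a subsolution of the heat equation.
Therefore $\tau|\nabla^2v(t)|^2\leq G^2$, which is (iii).
\end{proof}

\begin{corollary}\label{psi}
Assume that $|\Rm|\leq A/t$ on $(0,T']$, with $A\geq1$. For $x\in X$, let
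$\psi_x$ be the solution of the heat equation with initial value
$d_0(x,\cdot)$. Then on $(0,T']$
\[ |\nabla\psi_x|\leq1,\qquad |\Delta\psi_x|\leq C_n\sqrt{A/t},\qquad
   |\psi_x(\cdot,t)-d_0(x,\cdot)|\leq C_n\sqrt{At}. \]
\end{corollary}

\begin{proof}
The first two inequalities are parts (i) and (iii) of Lemma \ref{bernstein}.
The third is the time integral of the second.
\end{proof}

\section{Growth of the Ricci potential}\label{static}

Let $X\in\KK$. By the $\partial\bar\partial$-lemma, its Ricci form can be
written as
\[ \rho=\alpha_0+\ddb u_0, \]
with $\alpha_0$ harmonic. In this section we prove the following proposition.

\begin{proposition}\label{initial}
There are constants $\kappa_0,L\geq1$, depending only on $n,D,\Lambda$, such
that
\begin{description}
\item[(i)] $\sqrt{1+|\alpha_0|^2}\leq\kappa_0$ and
$\ddb u_0\geq-\kappa_0\omega$;
\item[(ii)] for all $x,y\in X$ and $0<r\leq\frac12\kappa_0^{-1/2}$,
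\[ u_0(y)\leq\max_{B(x,r)}u_0+L\,\frac{d(x,y)}r. \]
\end{description}
\end{proposition}

\subsection{A three circle lemma}

For logarithms of moduli of holomorphic functions, the argument below is due to
Liu \cite{Liu3}.

\begin{lemma}\label{circles}
Let $\kappa>0$ and $r_0=\kappa^{-1/2}$. Assume that $\Bis\geq-\kappa$, and let
$u$ be a smooth function with $\ddb u\geq-\kappa\omega$. Fix $x\in X$, and put
\[ S(r)=\max_{B(x,r)}u,\qquad a=3\big(S(r_0)-S(r_0/2)\big)+4. \]
Then for $0<r\leq r_0/2$ and $r\leq r'\leq r_0$,
\[ S(r')-S(r)\leq a\log(r'/r). \]
\end{lemma}

\begin{proof}
Rescaling the metric, we may assume that $\kappa=r_0=1$. Let $\phi$ be a
function on $(0,1]$ with
\[ \phi'(s)=\frac as\,e^{-s^2/2}-2s. \]
Since $a\geq4$, we have $0<\phi'(s)\leq a/s$. A direct computation gives
\begin{equation}\label{phi}
 \phi''+\Big(\frac1s+s\Big)\phi'\leq-4,\qquad
 \phi(1)-\phi(\tfrac12)\geq0.4\,a-\tfrac34>S(1)-S(\tfrac12).
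\end{equation}
Write $d=d(x,\cdot)$. Consider the function $v=u-\phi(\max(d,r))$ on $B(x,1)$,
and let $y$ be a point where it is maximal. We claim that $d(y)\leq r$.

The maximum of $v$ over $B(x,\frac12)$ is at least $S(\frac12)-\phi(\frac12)$.
By \eqref{phi}, this exceeds $S(1)-\phi(1)$. Hence $d(y)\neq1$.

Suppose that $r<d(y)<1$, and assume first that $d$ is smooth at $y$. Let
$\gamma$ be the minimal geodesic from $x$ to $y$, and $e=\nabla d(y)$. The
field $J\gamma'$ is parallel, and the plane $\langle\gamma',J\gamma'\rangle$ has
curvature at least $-1$. Applying the second variation formula to the field
$\sinh(s)\,J\gamma'(s)$, we obtain
\[ \nabla^2d(Je,Je)\leq\coth d\leq\frac1d+d. \]
Also, $\nabla^2d(e,e)=0$. Since $y$ is a local maximum of $u-\phi(d)$,
\eqref{levi} and \eqref{phi} give
\[ -2\leq\nabla^2u(e,e)+\nabla^2u(Je,Je)\leq-4, \]
a contradiction. If $y$ lies in the cut locus of $x$, we replace $d$ by
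$\epsilon+d(\gamma(\epsilon),\cdot)$. This function is smooth near $y$, is not
less than $d$, and agrees with $d$ at $y$. As $\phi$ is increasing, we get the
same contradiction for small $\epsilon$.

Thus $v\leq S(r)-\phi(r)$ on $B(x,1)$. It follows that
$S(r')-S(r)\leq\phi(r')-\phi(r)\leq a\log(r'/r)$.
\end{proof}

\subsection{Proof of Proposition \ref{initial}}

By \eqref{weitz} and Kato's inequality, $\Delta|\alpha_0|\geq-C_n|\alpha_0|$ in
the weak sense. The form $\rho+n\omega$ is semipositive, so its norm is at most
its trace. Therefore the mean value of $|\rho|$ is at most $|\Lambda|+C_n$.
Harmonic forms are orthogonal to exact forms, and hence
\[ \frac1{\Vol X}\int_X|\alpha_0|^2\,dV
  =\frac1{\Vol X}\int_X\langle\alpha_0,\rho\rangle\,dV
  \leq(|\Lambda|+C_n)\max|\alpha_0|. \]
Theorem \ref{moser} now bounds $\max|\alpha_0|$ in terms of $n,D,\Lambda$.
Since $\ddb u_0=\rho-\alpha_0$, this proves (i). The bound on $\overline R$ is
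used only here.

To prove (ii), put $r_0=\kappa_0^{-1/2}$, $d=d(x,\cdot)$ and
$S(r)=\max_{B(x,r)}u_0$. We first show that
\begin{equation}\label{global}
 \max_Xu_0\leq S(r_0/2)+b,\qquad b=b(n,D,\Lambda).
\end{equation}
Let $\lambda=1+(2n-1)\coth(r_0/2)$, and choose $b$ with
$b\lambda e^{-\lambda D}>2n\kappa_0$. Outside of $B(x,r_0/2)$, the Laplacian
comparison theorem gives $\Delta d\leq\lambda-1$ in the barrier sense. In this
region, therefore,
\[ \Delta\big(u_0+be^{-\lambda d}\big)
   \geq-2n\kappa_0+b\lambda e^{-\lambda d}>0. \]
So $u_0+be^{-\lambda d}$ attains its maximum in $B(x,r_0/2)$, and
\eqref{global} follows.

By \eqref{global}, the constant $a$ of Lemma \ref{circles} is at most $3b+4$.
For $d(y)\leq r$, the inequality (ii) is trivial. For $r<d(y)\leq r_0$, Lemma
\ref{circles} gives
\[ u_0(y)-S(r)\leq a\log\frac{d(y)}r\leq a\,\frac{d(y)}r. \]
For $d(y)>r_0$, the same lemma and \eqref{global} give
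\[ u_0(y)-S(r)\leq b+a\log\frac{r_0}{2r}\leq(a+b)\,\frac{d(y)}r. \]
This proves Proposition \ref{initial}, with $L=4b+4$. $\blacksquare$

\section{The Ricci potential along the flow}\label{upper}

\subsection{Controlled intervals}

Let $X\in\KK$, and let $g(t)$ be its Ricci flow. Define $u(t)$ and $\alpha(t)$
by
\[ \partial_tu=\Delta u,\qquad u(0)=u_0,\qquad \alpha=\rho-\ddb u. \]
Then $\alpha$ is closed, $\alpha(0)=\alpha_0$, and
\begin{equation}\label{alpha}
 R=\Delta u+\tr\alpha,\qquad
 \partial_t\alpha=\ddb(R-\Delta u)=\Delta_H\alpha.
\end{equation}

We fix a small constant $\epsilon_n\in(0,1)$, depending only on $n$. The
finitely many conditions on it will appear in the proofs.

\begin{definition}\label{controlled}
Let $A\geq2$ and $K\geq\kappa_0$. An interval $[0,T']$ is called
{\bf $(A,K)$-controlled} if $AKT'\leq\epsilon_n$, the flow exists on $[0,T']$,
and on $X\times[0,T']$ we have
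\begin{align}
 t\,|\Rm|&\leq A, & \sqrt t\,|\nabla u|&\leq A, \label{HA}\\
 \ell&\leq K, & |\alpha|&\leq K. \label{HK}
\end{align}
\end{definition}

On a controlled interval $\Ric\geq-2nKg$, so $g(t)\leq e^{4nKt}g(0)$. For small
$\epsilon_n$ this gives
\begin{equation}\label{dist}
 d_t\leq2d_0.
\end{equation}

The purpose of this section is to improve \eqref{HA}. It is important that the
constant $A$ below does not depend on $K$.

\begin{proposition}\label{improveA}
There exists $A=A(n,D,\Lambda)\geq2$ such that, for every $K\geq\kappa_0$, on
every $(A,K)$-controlled interval
\[ t\,|\Rm|\leq A/2,\qquad \sqrt t\,|\nabla u|\leq A/2. \]
\end{proposition}

We deduce it from the following estimate for the oscillation of $u$.

\begin{lemma}\label{osc}
Let $[0,T']$ be $(A,K)$-controlled, and put $M=(24L+7)\log A+1$. Then for all
$s\in(0,T']$ and $x,y\in X$,
\[ |u(x,s)-u(y,s)|\leq M\Big(1+\frac{d_s(x,y)}{\sqrt s}\Big). \]
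\end{lemma}

\begin{proof}[Proof of Proposition \ref{improveA}]
Let $t\in(0,T']$ and $s=t/2$. The function
\[ v(x)=\min_{y\in X}\Big(u(y,s)+M\,\frac{d_s(x,y)}{\sqrt s}\Big) \]
is $(M/\sqrt s)$-Lipschitz. By Lemma \ref{osc}, $0\leq u(\cdot,s)-v\leq M$. We
let $v$ and $u(\cdot,s)-v$ evolve separately by the heat equation from time $s$
to time $t$. Parts (i) and (ii) of Lemma \ref{bernstein} give
\[ |\nabla u(t)|\leq\frac M{\sqrt s}+\frac M{\sqrt{2s}}\leq\frac{3M}{\sqrt t}. \]
This holds for all $t\in(0,T']$. By Lemma \ref{bernstein} (iii), we get
$t|\Delta u|\leq C_nM\sqrt A$. Using \eqref{alpha}, \eqref{HK}, Claim
\ref{algebra} and the inequality $Kt\leq1$, we obtain
\[ t\,|\Rm|\leq C_n\,t\,(|\Delta u|+K)\leq C_n(M\sqrt A+1). \]
Since $M$ grows as $\log A$, both this expression and $3M$ are at most $A/2$
when $A$ is sufficiently large in terms of $n$ and $L$.
\end{proof}

\subsection{The oscillation of the potential}

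\begin{proof}[Proof of Lemma \ref{osc}]
Put $\kappa=(2n+1)K$ and $r_0=\kappa^{-1/2}$. By \eqref{HK} and Claim
\ref{algebra}, on $[0,T']$ we have
\[ \Bis\geq-\kappa,\qquad \ddb u=\rho-\alpha\geq-\kappa\omega. \]
Thus Lemma \ref{circles} applies at each time. Fix $x$, and let $S_s(r)$ be the
maximum of $u(\cdot,s)$ on $B_s(x,r)$. We estimate $S_s(r_0)-S_s(r_0/2)$ by
comparing both terms with $S_0(r_0/4)$.

By Proposition \ref{initial} (ii), with $r=r_0/4$, the inequality
\[ u\leq S_0(r_0/4)+\frac{4L}{r_0}\,\psi_x \]
holds at time $0$. Both sides solve the heat equation, so it holds at time $s$.
By Corollary \ref{psi}, on $B_s(x,r_0)$ we have
\[ \psi_x(\cdot,s)\leq\psi_x(x,s)+r_0\leq C_n\sqrt{As}+r_0\leq2r_0, \]
because $AKs\leq\epsilon_n$. Therefore
\[ S_s(r_0)\leq S_0(r_0/4)+8L. \]

In the other direction, $\partial_tu=\Delta u\geq-2n\kappa$, and hence
$u(\cdot,s)\geq u_0-1$. By \eqref{dist}, $B_0(x,r_0/4)\subset B_s(x,r_0/2)$.
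Therefore
\[ S_s(r_0/2)\geq S_0(r_0/4)-1. \]

We see that the constant $a$ of Lemma \ref{circles} is at most
$3(8L+1)+4=24L+7$. Since $\sqrt s\leq r_0$ and $A\geq2$, we may apply that lemma
with $r=\sqrt s/A$ and $r'=\sqrt s$. By \eqref{HA},
$S_s(\sqrt s/A)\leq u(x,s)+1$. Consequently,
\[ S_s(\sqrt s)\leq u(x,s)+M. \]
As $x$ is arbitrary, the values of $u(\cdot,s)$ at two points at distance at
most $\sqrt s$ differ by at most $M$. Subdividing a minimal geodesic, we obtain
Lemma \ref{osc}.
\end{proof}

\section{The lower bound for the curvature}\label{lower}

In this section we improve \eqref{HK}.

\begin{proposition}\label{improveK}
For every $A\geq2$ there exists $W=W(n,A)\geq1$ such that, for every
$K\geq\kappa_0$, on every $(A,K)$-controlled interval
\[ \ell\leq2W,\qquad |\alpha|\leq2\kappa_0W. \]
\end{proposition}

\subsection{Reduction to a linear equation}

Let $w>0$ be the solution of
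\[ \partial_tw=\Delta w+Rw,\qquad w(\cdot,0)=1. \]
By Proposition \ref{bcw}, Lemma \ref{forms} and \eqref{alpha}, on a controlled
interval both $\ell$ and $\sqrt{1+|\alpha|^2}$ are subsolutions for the operator
$\partial_t-\Delta-R-C_nK$. Their initial values are at most $1$ and
$\kappa_0$, respectively. The maximum principle gives
\[ \ell\leq e^{C_nKt}w\leq2w,\qquad
   |\alpha|\leq\kappa_0e^{C_nKt}w\leq2\kappa_0w. \]
Thus Proposition \ref{improveK} is a consequence of the next lemma.

\begin{lemma}\label{wbound}
On an $(A,K)$-controlled interval, $w\leq W(n,A)$.
\end{lemma}

The bound $|R|\leq C_nA/t$ is not integrable at $t=0$, so Lemma \ref{wbound}
does not follow from the maximum principle. We compare the measures $w\,dV$ and
$dV$ at the scale $\sqrt t$ instead.

\subsection{Weighted volumes}

\begin{proof}[Proof of Lemma \ref{wbound}]
In this proof, $C_A$ denotes positive constants which depend only on $n$ and
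$A$. Let $m$ be the maximum of $w$ on $X\times[0,T']$, attained at $(x,t)$. We
may assume that $t>0$. Write $\psi=\psi_x$, and for $s\in[0,t]$ put
\[ E=e^{-\psi/\sqrt t},\qquad I(s)=\int_XE\,dV_s,\qquad
   I_w(s)=\int_XwE\,dV_s. \]
These integrals are continuous in $s$ and smooth for $s>0$, and
$I(0)=I_w(0)$.

\medskip
{\bf Step 1.} We show that
\begin{equation}\label{step1}
 I_w(t)\leq C_A\,I(t).
\end{equation}
Since $\partial_s(w\,dV)=\Delta w\,dV$, integration by parts and Corollary
\ref{psi} give
\[ I_w'=\int_Xw\,(\partial_s+\Delta)E\,dV
  =\int_XwE\Big(\frac{|\nabla\psi|^2}t-\frac{2\Delta\psi}{\sqrt t}\Big)dV
  \leq\Big(\frac1t+\frac{C_A}{\sqrt{st}}\Big)I_w. \]
To estimate $I'$, we substitute $R=\Delta u+\tr\alpha$ and integrate by parts
the term with $\Delta u$:
\[ I'=-\int_XE\Big(\frac{\Delta\psi}{\sqrt t}+R\Big)dV
   =-\int_XE\Big(\frac{\Delta\psi+\langle\nabla\psi,\nabla u\rangle}{\sqrt t}
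     +\tr\alpha\Big)dV. \]
By \eqref{HA}, \eqref{HK} and Corollary \ref{psi},
\[ I'\geq-\Big(\frac{C_A}{\sqrt{st}}+C_nK\Big)I. \]
Now $\int_0^t(st)^{-1/2}ds=2$ and $Kt\leq1$. Integrating the derivative of
$\log(I_w/I)$ over $[0,t]$, we obtain \eqref{step1}.

\medskip
{\bf Step 2.} We show that, for some $\delta=\delta(n,A)\in(0,1]$,
\begin{equation}\label{step2}
 m\cdot\Vol_tB_t(x,\delta\sqrt t)\leq C_A\,I_w(t).
\end{equation}
On the interval $[t/2,t]$ we have $|R|\leq C_A/t$ and
$|\nabla R|\leq C_At^{-3/2}$. The second inequality is Shi's estimate
\cite{Shi89}, which does not involve the injectivity radius. The function $w$
satisfies
\begin{align*}
 (\partial_s-\Delta)\,w^2&=-2|\nabla w|^2+2Rw^2,\\
 (\partial_s-\Delta)|\nabla w|^2&\leq2R|\nabla w|^2+2w|\nabla R|\,|\nabla w|.
\end{align*}
Hence, for $c=c(n,A)$ sufficiently large, the function
$Q=(s-t/2)|\nabla w|^2+cw^2$ satisfies $(\partial_s-\Delta)Q\leq C_Am^2/t$ on
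this interval. By the maximum principle, $|\nabla w(t)|\leq C_Am/\sqrt t$.
Therefore $w(\cdot,t)\geq m/2$ on $B_t(x,\delta\sqrt t)$, for a suitable
$\delta$. On this ball $\psi(\cdot,t)\leq C_A\sqrt t$ by Corollary \ref{psi},
and \eqref{step2} follows.

\medskip
{\bf Step 3.} We show that
\begin{equation}\label{step3}
 I(t)\leq C_A\Vol_tB_t(x,\delta\sqrt t).
\end{equation}
Corollary \ref{psi} and \eqref{dist} give
$\psi(\cdot,t)\geq\frac12d_t(x,\cdot)-C_A\sqrt t$. Consequently,
\[ I(t)\leq C_A\sum_{k\geq1}e^{-k/2}\Vol_tB_t(x,k\sqrt t). \]
The Ricci curvature of the metric $g(t)/t$ is at least
$-2nKt\geq-2n\epsilon_n$. For small $\epsilon_n$, the Bishop--Gromov inequality
yields
\[ \Vol_tB_t(x,k\sqrt t)\leq C_A\,k^{2n}e^{k/4}\Vol_tB_t(x,\delta\sqrt t). \]
Summing over $k$, we obtain \eqref{step3}.

\medskip
When \eqref{step1}, \eqref{step2} and \eqref{step3} are combined, the volume of
the ball cancels. We are left with $m\leq C_A$. This proves Lemma \ref{wbound}
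and Proposition \ref{improveK}.
\end{proof}

\section{Smoothing and topological finiteness}\label{last}

\subsection{The smoothing theorem}

\begin{theorem}\label{main}
There are positive constants $T$ and $C$, depending only on $n,D,\Lambda$, such
that for every $X\in\KK$ the Ricci flow exists on $[0,T]$, and for $0<t\leq T$
\[ |\Rm|\leq\frac Ct,\qquad \Bis\geq-C,\qquad
   d_0-C\sqrt t\leq d_t\leq e^{Ct}d_0. \]
\end{theorem}

\begin{proof}
We choose the constants in the following order. Take $\kappa_0$ and $L$ from
Proposition \ref{initial}, then $A$ from Proposition \ref{improveA}, then $W$
from Proposition \ref{improveK}. Put
\[ K=4\kappa_0W,\qquad T=\frac{\epsilon_n}{AK}. \]
At $t=0$ the inequalities \eqref{HA} and \eqref{HK} are strict, so every
sufficiently short interval is $(A,K)$-controlled. Let $T^*\in(0,T]$ be the
supremum of those $T'$ for which $[0,T']$ is $(A,K)$-controlled.

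The curvature is bounded on $[0,T^*)$. Hence the flow extends past $T^*$, and
$[0,T^*]$ is controlled. By Propositions \ref{improveA} and \ref{improveK}, on
$[0,T^*]$ the inequalities \eqref{HA} and \eqref{HK} hold with $A/2$ and $K/2$
in place of $A$ and $K$. If $T^*<T$, then by continuity a longer interval is
controlled, contrary to the choice of $T^*$. Thus $T^*=T$.

The curvature bounds and the upper bound for $d_t$ now follow from \eqref{HA},
\eqref{HK} and Claim \ref{algebra}. Finally, Corollary \ref{psi} gives
\[ d_0(x,y)\leq\psi_x(y,t)-\psi_x(x,t)+C_n\sqrt{At}
   \leq d_t(x,y)+C_n\sqrt{At}. \]
Theorem \ref{main} is proven.
\end{proof}

\begin{remark}\label{necessary}
Suppose that the Ricci flow of a K\"ahler manifold exists on $[0,T]$. Then
$[\omega]-4\pi Tc_1(X)$ is a K\"ahler class. Multiplying it by
$[\omega]^{n-1}$ and using \eqref{mean}, we find that $\overline R<n/T$. Thus,
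in a family of manifolds with $\Bis\geq-1$ and bounded diameter, the existence
time of the flow is bounded below if and only if $\overline R$ is bounded above.
\end{remark}

\subsection{Applications to Betti numbers}

We need two results from Riemannian geometry.

\begin{theorem}\label{riem}
Consider closed Riemannian manifolds of a given dimension, with diameter at
most $D'$ and sectional curvature between $-k$ and $k$.
\begin{description}
\item[(i)] The sum of their Betti numbers over any field is bounded in terms of
$k$, $D'$ and the dimension.
\item[(ii)] Those which have finite fundamental group and admit a symplectic
form belong to finitely many diffeomorphism types.
\end{description}
\end{theorem}

\begin{proof}
Part (i) is due to Gromov \cite{Gromov}, and needs only the lower curvature
bound. Part (ii) is due to Fang and Rong \cite{FangRong}.
\end{proof}

\begin{corollary}\label{betti}
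For $X\in\KK$ and any field $F$,
\[ \sum_i\dim H^i(X,F)\leq C(n,D,\Lambda). \]
The manifolds in $\KK$ with finite fundamental group belong to finitely many
diffeomorphism types.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the K\"ahler metric $g(T)$ has $|\Rm|\leq C/T$ and
diameter at most $e^{CT}D$. Apply Theorem \ref{riem}.
\end{proof}

\begin{corollary}\label{nonuniruled}
Let $X$ be a K\"ahler manifold which is not uniruled, with $\Bis\geq-1$ and
$\diam X\leq D$. Then $X\in\mathcal K(n,D,0)$. In particular, Theorem
\ref{main} and Corollary \ref{betti} hold for such manifolds with constants
depending only on $n$ and $D$.
\end{corollary}

\begin{proof}
The canonical class of a compact K\"ahler manifold which is not uniruled is
pseudoeffective. This is proven in \cite{BDPP} for projective manifolds, and in
\cite{Ou} in general. Hence $c_1(X)\cdot[\omega]^{n-1}\leq0$, and
$\overline R\leq0$ by \eqref{mean}.
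\end{proof}

\begin{corollary}\label{curves}
Let $X$ be a projective manifold, and $\omega$ a K\"ahler form whose class is a
real multiple of an integral class. Assume that $\Bis\geq-1$ and
$\diam X\leq D$. Then for every $a>0$, either $X$ is covered by rational curves
of area at most $a$, or its Betti numbers over any field are bounded in terms
of $n$, $D$ and $a$.
\end{corollary}

\begin{proof}
If $\overline R\leq8\pi n^2/a$, we apply Corollary \ref{betti}. Otherwise, let
$Z\subset X$ be a general complete intersection curve, with class proportional
to $[\omega]^{n-1}$. Then $c_1(X)\cdot Z>0$. By the theorem of Miyaoka and Mori
\cite{MM}, through each point of $Z$ there passes a rational curve of area at
most
\[ 2n\,\frac{[\omega]\cdot Z}{c_1(X)\cdot Z}=\frac{8\pi n^2}{\overline R}<a. \]
The curves $Z$ sweep out a dense subset of $X$. A limit of rational curves of
bounded area is a union of rational curves, so such curves pass through every
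point of $X$.
\end{proof}

\end{document}
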